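\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{defi}[lemma]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Isospectral Sets at Acceleration One]{The Isospectral Set of a Critical or Supercritical Quasi-Periodic Jacobi Matrix of Acceleration One}
\author{Claude}
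\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isospectral problem in the class of analytic one-frequency Jacobi matrices with Diophantine frequency whose acceleration equals one on the spectrum. This class contains the critical and supercritical almost Mathieu operators and the large cosine-like potentials, to which the reflectionless inverse theory does not apply.

The isospectral set is not a torus. We attach to each operator a holomorphic germ along the spectrum, its multiplier, and determine exactly which germs occur. Two isospectral operators have the same multiplier if and only if they differ by a shift and a generalized Toda map, and this shift and this map are unique. The main step is a rigidity theorem for $\SL(2,\R)$ cocycles: at acceleration one, the density of states determines the family of transfer matrices up to analytic conjugacy and an energy-dependent translation of the phase.
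\end{abstract}


\maketitle

\tableofcontents

\section{Introduction and Statement of the Main Results}\label{sec.1}

Let $a>0$ and $b$ be real-analytic functions on $\T=\R/\Z$. Fix $\alpha\in\R$ such that
\begin{equation}\label{eq:dioph}
\operatorname{dist}(n\alpha,\Z)\ge \gamma |n|^{-\tau},\quad n\in\Z\setminus\{0\},
\end{equation}
for some $\gamma,\tau>0$. Consider the Jacobi matrices on $\ell^2(\Z)$ given by
\[
[J_\theta u]_n=a_nu_{n+1}+a_{n-1}u_{n-1}+b_nu_n,\qquad a_n=a(\theta+n\alpha),\quad b_n=b(\theta+n\alpha).
\]
We write $J=(a,b)$ for this family and $\cJ$ for the set of all such families. The spectrum $\Sigma$ and the integrated density of states $N$ do not depend on $\theta$. The transfer matrix
\begin{equation}\label{eq:transfer}
A(E,z)=\frac1{a(z)}\begin{bmatrix}E-b(z)&-1\\ a(z)^2&0\end{bmatrix}
\end{equation}
propagates the vectors $(u_n,a_{n-1}u_{n-1})$. Denote by $L(E,y)$ the Lyapunov exponent of $A(E,\cdot+iy)$ over the rotation by $\alpha$, and put $L(E)=L(E,0)$. By the Thouless formula,
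\begin{equation}\label{eq:thouless}
L(E)=\int\log|E-x|\,dN(x)-\int_\T\log a\,d\theta,\qquad E\in\C .
\end{equation}
We call $J,J'\in\cJ$ \emph{isospectral} if $L=L'$ on $\C$. This means that they have the same $N$ and the same mean of $\log a$. For Schr\"odinger operators, where $a=1$, it means just $N=N'$.

Avila's acceleration \cite{A} is the integer
\[
\omega(E)=\lim_{y\downarrow0}\frac{L(E,y)-L(E)}{2\pi y}.
\]
It vanishes on the spectrum when the potential is small. An energy $E\in\Sigma$ with $\omega(E)\ge1$ is called critical if $L(E)=0$ and supercritical if $L(E)>0$.

\begin{defi}
Let $\cJ_1$ be the set of $J\in\cJ$ with $\omega(E)=1$ for all $E\in\Sigma$. For $J\in\cJ_1$, let $\Iso(J)$ be the set of all $J'\in\cJ_1$ isospectral with $J$.
\end{defi}

The almost Mathieu operator, $a=1$, $b=2\lambda\cos2\pi\theta$, belongs to $\cJ_1$ for every $\lambda\ge1$; see \cite{A}. So do its small analytic perturbations when $\lambda>1$, and the potentials $\lambda v$ with $\lambda$ large, where $v$ has exactly two critical points, both non-degenerate. These are operators of Type~I in the sense of Ge, Jitomirskaya and You, whose direct spectral theory is developed in \cite{GJY,GJY2,GJ}.

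For small potentials the isospectral problem is well understood. Using the multi-scale analysis of \cite{DG,DGL}, Damanik, Goldstein and Lukic \cite{DGL2} proved that the reflectionless potentials isospectral with a small analytic quasi-periodic potential on the line form a torus, and that all of them are again analytic and quasi-periodic. This led to the integration of the KdV equation with such data \cite{BDGL}. Isospectral sets of reflectionless Jacobi matrices are described in \cite{SY,GKT}. These theories rest on absolutely continuous spectrum, which is absent in the examples above.

Much less is known without it. Craig \cite{Cr} and P\"oschel \cite{Po} constructed localized almost periodic operators from prescribed eigenvalues. Knill \cite{Kn} showed that Toda flows deform ergodic Jacobi matrices isospectrally; see also \cite{HR,OR,Re}. To our knowledge, the isospectral set had not been determined for any analytic family of critical or supercritical type. We determine $\Iso(J)$ for every $J\in\cJ_1$. The answer involves an invariant and a group.

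Throughout, $z\in\C/\Z$ and
\[
y=\im z,\qquad \zeta=e^{2\pi iz},\qquad q=e^{2\pi i\alpha},\qquad F^*(E,z)=\overline{F(\bar E,\bar z)} .
\]
We call $F$ \emph{real} if $F^*=F$. A \emph{conjugacy} from $A$ to $A'$ is a holomorphic $\SL(2,\C)$-valued function $B$ with $B(z+\alpha)A(z)=A'(z)B(z)$. We denote by $\cO(\Sigma)$ the space of germs along $\Sigma$ of real holomorphic functions.

\begin{defi}\label{def:mu}
Let $J\in\cJ_1$. For small $y_0>0$ and $E$ sufficiently close to $\Sigma$, the cocycle $A(E,\cdot)$ is conjugate, near the line $y=y_0$, to
\[
\diag\big(\mu_J(E)\zeta^{-1},\ \mu_J(E)^{-1}\zeta\big),
\]
the first entry being the expanding one; see Section~\ref{sec.2}. Here $\mu_J$ is a non-vanishing holomorphic germ along $\Sigma$, unique up to a locally constant factor with values in $q^\Z$. We call it the \emph{multiplier} of $J$.

Let $\cM(J)$ be the set of all non-vanishing holomorphic germs $\mu$ along $\Sigma$, taken modulo such factors, which obey
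\begin{equation}\label{eq:admissible}
\log|\mu|=L\ \text{ on }\Sigma,\qquad \log|\mu|<L\ \text{ at all non-real points near }\Sigma .
\end{equation}
\end{defi}

The set $\cM(J)$ depends only on $L$, and \eqref{eq:admissible} is a convex condition on $\log\mu$.

\begin{defi}\label{def:toda}
Set $(SJ)_\theta=J_{\theta+\alpha}$. Let $f\in\cO(\Sigma)$. Suppose that for each $\theta$,
\[
e^{f(J_\theta)}=R_\theta^TR_\theta,
\]
where $R_\theta$ and $R_\theta^{-1}$ are bounded, real and upper triangular, with positive diagonal. Then we set $(T_fJ)_\theta=R_\theta J_\theta R_\theta^{-1}$.
\end{defi}

The factor $R_\theta$ is unique. Indeed, the quotient of two such factors is orthogonal and upper triangular together with its inverse, so it is the identity. The definition is the QR form of the Toda hierarchy \cite{Sy,DLT,Kn}. The Toda lattice itself corresponds to $f(E)=tE$.

\begin{thma}
Let $J\in\cJ_1$. The following statements hold.

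$(1)$ The map $J'\mapsto\mu_{J'}$ sends $\Iso(J)$ onto $\cM(J)$.

$(2)$ For every $f\in\cO(\Sigma)$, the map $T_f$ is defined on $\Iso(J)$ and preserves it. The maps $S^nT_f$ form a free action of the group $\Z\times(\cO(\Sigma)/\R)$ on $\Iso(J)$.

$(3)$ The orbits of this action are exactly the fibers of the map in $(1)$.

$(4)$ If $J'\in\Iso(J)$, then $\mu_{J'}=\mu_Je^{-2\pi ig}$ with $g\in\cO(\Sigma)$, and there is a real-analytic $\SL(2,\R)$-valued function $B$ near $\Sigma\times\T$ such that
\begin{equation}\label{eq:twist}
B(E,z+\alpha)\,A(E,z+g(E))=A'(E,z)\,B(E,z).
\end{equation}
In particular, $E\in\Sigma$ is an eigenvalue of $J'_\theta$ if and only if it is an eigenvalue of $J_{\theta+g(E)}$.
\end{thma}

Thus the compact torus of the small coupling theory is replaced by the non-compact group $\Z\times(\cO(\Sigma)/\R)$, on which the Toda flows are straight lines that never close. Moreover, there is an infinite-dimensional family of such fibers, indexed by $\cM(J)$.

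For the almost Mathieu operator with $\lambda\ge1$, one has $L(E,y)=\log\lambda+2\pi|y|$ for $E\in\Sigma$ \cite{BJ,A}. Letting $y\to\infty$ shows that $\mu_J=-\lambda$, and we obtain the following.

\begin{corollary}\label{cor:amo}
Let $J$ be the almost Mathieu operator with $\lambda\ge1$, and let $G=L-\log\lambda$ be the Green function of $\C\setminus\Sigma$. Then $\Iso(J)$ is a disjoint union of free orbits of $\Z\times(\cO(\Sigma)/\R)$. The orbits correspond bijectively to the germs $g\in\cO(\Sigma)$ with
\[
2\pi|\im g(E)|<G(E)\quad\text{for non-real $E$ near }\Sigma,
\]
taken modulo locally constant functions with values in $\Z+\alpha\Z$.
\end{corollary}

Theorem~A also gives a rigidity statement. Call $J$ \emph{symmetric} if $b(-\theta)=b(\theta)$ and $a(-\theta-\alpha)=a(\theta)$. A Schr\"odinger operator with an even potential is symmetric.

\begin{corollary}\label{cor:even}
Let $J\in\cJ_1$ be symmetric.

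$(1)$ The set $\Iso(J)$ has at most countably many symmetric elements.

$(2)$ Assume that $L>0$ on $\Sigma$. Let $J^{(t)}\in\cJ$ be a path of symmetric isospectral families through $J$, continuous in the supremum norm on a strip around $\T$. Then the path is constant.
\end{corollary}

In particular, the supercritical almost Mathieu operator cannot be deformed through even analytic potentials without changing its density of states.

The core of Theorem~A is local in the energy and does not use the Jacobi form.

\begin{thmb}
Let $E_0\in\R$, and let $A,A'$ be real holomorphic $\SL(2,\C)$-valued functions near $\{E_0\}\times\T$. Assume that $A(E_0,\cdot)$ and $A'(E_0,\cdot)$ are homotopic to constants in $\SL(2,\R)$, and that the following conditions hold:
\begin{itemize}
\item[(i)] For each non-real $E$ near $E_0$, both cocycles are conjugate near $\T$ to one and the same constant matrix $\diag(\kappa,\kappa^{-1})$ with $|\kappa|>1$.
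\item[(ii)] Both have acceleration one at $E_0$ and along a common sequence of real energies $E_j\to E_0$, $E_j\ne E_0$.
\end{itemize}
Then there exist a real holomorphic function $g$ near $E_0$ and a holomorphic $\SL(2,\C)$-valued function $B$ near $\{E_0\}\times\T$ which obey \eqref{eq:twist}. The function $g$ is unique modulo $\Z+\alpha\Z$. For given $g$, the function $B$ is unique up to sign.
\end{thmb}

\begin{remark}
Theorem~B applies to the Sturm--Liouville equation of \cite{DG,DGL2} with two frequencies, $-\psi''+U(x,\theta+\alpha x)\psi=E\psi$, with no restriction on the size of the analytic function $U$. One takes for $A$ the transfer matrix over $[0,1]$. If two such equations have the same density of states, then they have the same Floquet exponent \cite{JM}, and (i) holds.
\end{remark}

\begin{remark}
We do not treat higher acceleration. We also do not know whether a family outside $\cJ_1$ can be isospectral with some $J\in\cJ_1$. If $L>0$ on $\Sigma$, this cannot happen near $J$; see the proof of Corollary~\ref{cor:even}. Finally, we do not determine which elements of $\Iso(J)$ have $a=1$.
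\end{remark}

Let us describe the proof and the origin of its tools. By Avila's theory, for non-real $E$ the function $L(E,\cdot)$ has one corner on each side of $y=0$. Across a single corner we reduce the cocycle to a normal form which depends only on spectral data. This is Birkhoff's gluing construction for $q$-difference equations \cite{Bi}. It gives one conjugacy above $\T$ and another below, with no estimates as $\im E\to0$.

The main new step, in Section~\ref{sec.3}, avoids such estimates. The lower conjugacy is described by one scalar function of $E$. We exhibit this function as an exponentially fast limit of functions that are holomorphic across the real axis. Hartogs' lemma then forces convergence on the spectrum as well.

In Section~\ref{sec.4} we construct the isospectral operators by dressing \cite{ZS}. As usual \cite{Zh}, solvability comes from a vanishing lemma; the required positivity is obtained here by averaging over the phase. In Section~\ref{sec.5} we identify the fibers with Toda orbits. The view of Toda maps as energy-dependent conjugacies of transfer matrices is emphasized in \cite{Re,OR}.

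\section{Hyperbolic Frames and the Multiplier}\label{sec.2}

We use the following known facts.

\begin{itemize}
\item[(F1)] (Avila \cite{A}.) For a holomorphic $\SL(2,\C)$ cocycle on a strip, the Lyapunov exponent $L(y)$ is convex and piecewise affine, with slopes in $2\pi\Z$. If $L(y_1)>0$, then the cocycle is uniformly hyperbolic on the line $y=y_1$ if and only if $L$ is affine near $y_1$.
\item[(F2)] Uniform hyperbolicity is an open condition. The stable and unstable directions depend holomorphically on $z$ and on holomorphic parameters; see \cite{A}.
\item[(F3)] The cocycle \eqref{eq:transfer} is uniformly hyperbolic on $\T$ exactly when $E\notin\Sigma$. The measure $dN$ has no atoms and has support $\Sigma$, so $\Sigma$ has no isolated points; see \cite{MJ}.
\end{itemize}

We write $\Pi^s,\Pi^u$ for the projections of the hyperbolic splitting of $A$, and $A^{(m)}(z)=A(z+(m-1)\alpha)\cdots A(z)$. For $\eta\ne0$, set
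\[
M(\eta)=\eta\,\Pi^s+\eta^{-1}\Pi^u .
\]

\begin{lemma}\label{lem:frame}
Let $D$ be a disc and $I$ an open interval. Let $A$ be holomorphic on $D\times\{y\in I\}$ and uniformly hyperbolic on every line. Then there are $d\in\Z$ and holomorphic functions $\kappa(E)\ne0$ and $P(E,z)\in\SL(2,\C)$ such that
\[
A(E,z)P(E,z)=P(E,z+\alpha)\diag(\kappa\zeta^{-d},\kappa^{-1}\zeta^{d}),\qquad L(E,y)=\log|\kappa|+2\pi dy .
\]
The function $P$ is unique up to a right factor $\diag(c(E)\zeta^n,c(E)^{-1}\zeta^{-n})$. Such a factor multiplies $\kappa$ by $q^{-n}$.
\end{lemma}

\begin{proof}
Holomorphic line bundles on the product of a disc and an annulus are trivial. Choose non-vanishing unstable and stable sections with determinant one. On the unstable section, $A$ acts by a factor $\zeta^{-d}e^{h(E,z)}$. By \eqref{eq:dioph}, Fourier series give a holomorphic solution $\psi$ of
\[
h(E,z)-\int h\,dz=\psi(E,z+\alpha)-\psi(E,z)
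\]
on the same open set. Rescaling the sections by $e^{\mp\psi}$ gives $P$. Uniqueness holds because a holomorphic solution of $\varphi(z+\alpha)=\mathrm{const}\cdot\varphi(z)$ is a monomial in $\zeta$.
\end{proof}

We call $P$ a \emph{frame} with \emph{factor} $\kappa\zeta^{-d}$. Conjugacies preserve hyperbolic splittings. Hence, if $P,P'$ are frames of $A,A'$ with the same factor, the conjugacies from $A$ to $A'$ are exactly the functions
\begin{equation}\label{eq:allconj}
P'\diag(k,k^{-1})P^{-1},\qquad k\text{ independent of }z .
\end{equation}

\begin{lemma}\label{lem:outside}
Let $J,J'\in\cJ$ be isospectral. Near each $E\in\C\setminus\Sigma$, the cocycles $A,A'$ have frames near $\T$ with $d=0$ and the same $\kappa$. The same holds near $E=\infty$. There the frames and the projections $\Pi^s,\Pi^u$ are holomorphic in $1/E$ and diagonal at $E=\infty$, and $\kappa/E$ is holomorphic and non-zero.
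\end{lemma}

\begin{proof}
Let $\im E>0$, and let $u$ be the solution of $J_\theta u=Eu$ which decays at $-\infty$. Summation by parts gives
\[
a_0\im(u_1\bar u_0)=\im E\sum_{n\le0}|u_n|^2>0 .
\]
So we may normalize $u_0=1$. Then $A$ acts on the corresponding unstable section by the factor $u_1$, which lies in the upper half-plane. Hence $d=0$, and we may take $\kappa=e^w$ with $w=\int\log u_1\,d\theta$. The function $w$ is holomorphic, $\re w=L$, and $w-\log E$ has a real limit at $i\infty$. Thus $L$ determines $w$. The lower half-plane follows by symmetry.

As $E\to\infty$, we have $E^{-1}A\to\diag(1/a,0)$. So the splitting is holomorphic in $1/E$ and tends to the coordinate axes, and the proof of Lemma~\ref{lem:frame} gives frames as stated.

On a disc around $\infty$ or around a point of $\R\setminus\Sigma$, the ratio $\kappa/\kappa'$ lies in $q^\Z$ at the non-real points. It is therefore constant, and a change of frame removes it.
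\end{proof}

\begin{lemma}\label{lem:mu}
Let $A$ be real and holomorphic near $\{E_0\}\times\T$, with acceleration one at $E_0\in\R$. Assume that for non-real $E$ it is uniformly hyperbolic on $\T$ with $d=0$. For each small $y_0>0$ there is a disc $D$ centered at $E_0$ such that the following statements hold.

$(1)$ There is a frame $P_+$ on $D\times\{y_0/2<y<2y_0\}$ with factor $\mu(E)\zeta^{-1}$. Up to a power of $q$, the germ of $\mu$ at $E_0$ is independent of all choices.

$(2)$ If $E_1\in D\cap\R$ has acceleration one, then $\log|\mu(E_1)|=L(E_1)$, and $\mu$ also represents the germ which $(1)$ attaches to $E_1$.

$(3)$ For $E\in D\setminus\R$, both $\log|\mu(E)|$ and $\log|\mu^*(E)|$ are smaller than $L(E)$, and for $|y|<2y_0$,
\begin{equation}\label{eq:max}
L(E,y)=\max\big\{L(E),\ \log|\mu(E)|+2\pi y,\ \log|\mu^*(E)|-2\pi y\big\}.
\end{equation}
\end{lemma}

\begin{proof}
For small $y>0$ we have $L(E_0,y)=L(E_0)+2\pi y>0$. By (F1) and (F2), $A(E,\cdot)$ is uniformly hyperbolic on any compact interval of such lines, provided $E$ is close to $E_0$. Now $(1)$ follows from Lemma~\ref{lem:frame}.

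In $(2)$, convexity shows that $L(E_1,\cdot)$ has slope $2\pi$ on all of $(0,2y_0)$. This gives both claims.

In $(3)$, the function $L(E,\cdot)$ is constant near $0$ and equals $\log|\mu|+2\pi y$ on $(y_0/2,2y_0)$. By (F1) there is no intermediate slope. For negative $y$, use $L(E,-y)=L(\bar E,y)$.
\end{proof}

\begin{remark}\label{rem:patch}
A compact set $\Sigma\subset\R$ can be covered by a finite chain of arbitrarily small discs centered on $\R$, such that only consecutive discs meet and every non-empty intersection meets $\Sigma$. Therefore germs which agree up to constant factors can be patched along $\Sigma$, by adjusting them from left to right.

For $J\in\cJ_1$, this and Lemma~\ref{lem:mu} justify Definition~\ref{def:mu} and show that $\mu_J\in\cM(J)$. Since $\Sigma$ has no isolated points, every $\mu\in\cM(J)$ has the form $\mu_Je^{-2\pi ig}$ with $g\in\cO(\Sigma)$.

Harnack's inequality in half-discs gives $L-\log|\mu_J|\ge c|\im E|$ near $\Sigma$. So for each $g\in\cO(\Sigma)$ we have $\mu_Je^{-2\pi itg}\in\cM(J)$ for all small real $t$. In this sense $\cM(J)$ is infinite-dimensional.
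\end{remark}

\begin{lemma}\label{lem:irred}
Let $A(z)$ be a real cocycle of acceleration one which is homotopic to a constant in $\SL(2,\R)$. Let $A'$ be any holomorphic $\SL(2,\C)$ cocycle. If $X$ is holomorphic near $\T$ and obeys $X(z+\alpha)A(z)=A'(z)X(z)$ and $\det X\equiv0$, then $X\equiv0$.
\end{lemma}

\begin{proof}
Suppose $X\not\equiv0$. The zero set of $X$ is invariant under the rotation, hence empty. So $\ker X$ is an $A$-invariant holomorphic line bundle. As in Lemma~\ref{lem:frame}, it has a non-vanishing section $s$ with $A(z)s(z)=c\zeta^{-d}s(z+\alpha)$. Then $L(y)=\big|\log|c|+2\pi dy\big|$. Since $L$ is even and has right slope $2\pi$ at $0$, we get $|c|=1$ and $d=\pm1$.

We also have $A(z)s^*(z)=\bar c\zeta^{d}s^*(z+\alpha)$. Hence $\det(s,s^*)$ is invariant under the rotation, and so it is constant. It is not zero, because proportional sections would have factors with equal winding numbers. Thus on $\T$ the real matrix $(\re s,\im s)$ is invertible, and it conjugates $A$ to a loop of rotations of degree $\pm1$. This contradicts the homotopy assumption.
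\end{proof}

The last lemma of this section is a form of Hartogs' lemma. No uniformity in $E$ is assumed in its hypothesis on the decay.

\begin{lemma}\label{lem:hartogs}
Let $h_m$ be holomorphic on a disc $D$ centered at $E_0\in\R$, where $m$ runs through an infinite set of positive integers. Assume that $|h_m|\le C^m$ on $D$ and that
\[
\limsup_{m\to\infty}m^{-1}\log|h_m(E)|<0\quad\text{for each }E\in D\setminus\R .
\]
Then there are $\delta>0$ and a neighborhood of $E_0$ on which $|h_m|\le e^{-\delta m}$ for all large $m$.
\end{lemma}

\begin{proof}
The functions $u_m=m^{-1}\log|h_m|$ are subharmonic and uniformly bounded above. Let $2r$ be the radius of $D$. By Fatou's lemma there is $\sigma>0$ such that the integral of $u_m$ over $D(E_0,r)$ is at most $-2\sigma$ for all large $m$.

If $|E-E_0|<\varepsilon$, then $D(E,r+\varepsilon)$ contains $D(E_0,r)$ and exceeds it in area by $O(\varepsilon)$. For small $\varepsilon$, the integral of $u_m$ over the larger disc is therefore at most $-\sigma$. The sub-mean value inequality finishes the proof.
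\end{proof}

\section{Local Rigidity of Isospectral Cocycles -- Proof of Theorem~B}\label{sec.3}

We first show that across one simple corner of $L(y)$, a cocycle is determined by its two factors.

\begin{lemma}\label{lem:birkhoff}
Let $A(z)$ be holomorphic near the strip $0\le y\le y_0$. Assume that it has a frame with constant factor $\kappa$ near $y=0$, and a frame with factor $\mu\zeta^{-1}$ near $y=y_0$. Then, near the closed strip, $A$ is conjugate to
\begin{equation}\label{eq:model}
\begin{bmatrix}\kappa+\kappa^{-1}+\mu\zeta^{-1}&-1\\1&0\end{bmatrix}.
\end{equation}
\end{lemma}

\begin{proof}
In the variable $\zeta$, the strip is an annulus. Extend the trivial rank two bundle over the disc containing $\zeta=\infty$ by means of the first frame, and over the disc containing $\zeta=0$ by means of the second. We get a holomorphic bundle with trivial determinant on the sphere.

The cocycle extends to a meromorphic map of this bundle over $\zeta\mapsto q\zeta$. On the two discs it is given by $\diag(\kappa,\kappa^{-1})$ and $\diag(\mu\zeta^{-1},\mu^{-1}\zeta)$. It has determinant one. Its only pole is a simple pole at the fixed point $0$, with residue conjugate to $\diag(\mu,0)$. At the fixed point $\infty$, its trace is $\kappa+\kappa^{-1}$.

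By the Birkhoff--Grothendieck theorem, the bundle is a sum of line bundles of degrees $n$ and $-n$, with $n\ge0$. Suppose $n\ge1$. The component of the cocycle from the first summand to the second is a holomorphic section of a line bundle of degree $1-2n<0$, so it vanishes. The diagonal components are then rational functions with product one and without poles outside $\zeta=0$. Hence they are constant, and the residue has trace zero. This contradicts $\mu\ne0$.

So the bundle is trivial. In a trivialization of determinant one, the cocycle has the form $A_0+A_1\zeta^{-1}$. After a constant conjugacy, $A_1=\diag(\mu,0)$. The determinant condition forces $(A_0)_{22}=0$, and then $(A_0)_{11}=\kappa+\kappa^{-1}$. A constant diagonal conjugacy now gives \eqref{eq:model}.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Apply Lemma~\ref{lem:mu} to $A$ and $A'$ with the same $y_0$ and $D$. We will shrink $D$ finitely many times.

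\smallskip
\emph{Step 1. Reduction to $\mu=\mu'$.} By (i), $L=L'$ off the real axis. Both functions are subharmonic, so $L=L'$ on $D$. By (ii) and Lemma~\ref{lem:mu}, $|\mu(E_j)|=|\mu'(E_j)|$ for large $j$. Hence $\mu\mu^*=\mu'\mu'^*$, and
\begin{equation}\label{eq:defg}
\mu'=\mu e^{-2\pi ig}
\end{equation}
with a real holomorphic $g$. We may assume $|\im g|<y_0/4$ on $D$.

The real family $\tilde A(E,z)=A(E,z+g(E))$ has a frame near $y=y_0$ with factor $\mu'\zeta^{-1}$. Let $E$ be non-real. By \eqref{eq:max}, the exponent of $\tilde A$ equals $L'(E,y)$ for $|y|\le y_0$. It is therefore constant and positive on an open interval which contains both $0$ and $-\im g(E)$. By (F1) and Lemma~\ref{lem:frame}, $\tilde A$ has a frame with factor $\kappa$ on the corresponding strip. So the pair $\tilde A,A'$ again satisfies the hypotheses. From now on we assume $\mu=\mu'$, and we look for $B$ with $g=0$.

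\smallskip
\emph{Step 2. Conjugacies on the two half-strips.} The functions $P_-=P_+^*$ and $P'_-=(P'_+)^*$ are frames near $y=-y_0$, with factor $\mu^*\zeta$. For non-real $E$, choose frames $P_0,P_0'$ near $y=0$ with factor $\kappa$. Set
\[
X_j=P_j'\diag(1,0)P_j^{-1},\qquad Y_j=P_j'\diag(0,1)P_j^{-1},\qquad j\in\{+,0,-\}.
\]
Each of these has rank one and intertwines $A$ with $A'$ near its own line. The functions $X_\pm,Y_\pm$ are holomorphic in $E$ on all of $D$.

Fix a non-real $E$. Lemma~\ref{lem:birkhoff} gives a conjugacy $B_+$ from $A$ to $A'$ near $0\le y\le y_0$. Applying it at $\bar E$ and reflecting, we get a conjugacy $B_-$ near $-y_0\le y\le0$. By \eqref{eq:allconj}, after a constant rescaling of the columns of $P_0'$,
\begin{equation}\label{eq:Bpm}
\begin{aligned}
B_+&=k_+X_++k_+^{-1}Y_+&&\text{near }y=y_0,\\
B_+&=X_0+Y_0&&\text{near }y=0,\\
B_-&=rX_0+r^{-1}Y_0&&\text{near }y=0,\\
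B_-&=kX_-+k^{-1}Y_-&&\text{near }y=-y_0,
\end{aligned}
\end{equation}
with non-zero numbers $k_+,r,k$ depending on $E$.

\smallskip
\emph{Step 3. The function $k^{-2}$ extends holomorphically near $E_0$.} Expand $X_+$ and $Y_-$ in Laurent series in $\zeta$, each near its own line. At $E=E_0$, the two sequences of coefficients are linearly independent. Otherwise the series of $X_+$ would converge near both lines, hence between them, contrary to Lemma~\ref{lem:irred}.

We can therefore select two scalar Laurent coefficients, forming a vector $\ell(\cdot)\in\C^2$, such that $\ell(Y_-)$ and $\ell(X_+)$ are independent at $E_0$. Put
\begin{align*}
v(E,t)&=\ell\big(P_-'(E,z+t)\diag(0,1)P_-(E,z)^{-1}\big),\\
w(E,t)&=\ell\big(P_+'(E,z+t)\diag(1,0)P_+(E,z)^{-1}\big).
\end{align*}
For small $D$ and $\varepsilon$, the determinant $\det(v,w)$ is bounded away from zero for $E\in D$ and real $t$ with $\operatorname{dist}(t,\Z)<\varepsilon$. We restrict $m$ to the positive integers with $\operatorname{dist}(m\alpha,\Z)<\varepsilon$. This set has bounded gaps.

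For a matrix function $F$ holomorphic near a horizontal line, define
\[
[F]_m=\ell\Big((\mu^*)^mq^{m(m-1)/2}\zeta^m\,(A')^{(m)}(z)\,F(z)\Big).
\]
Iterating the frame equations gives
\begin{equation}\label{eq:mainterms}
[Y_-]_m=v(E,m\alpha),\qquad [X_+]_m=(\mu\mu^*)^m\,w(E,m\alpha),
\end{equation}
as well as
\begin{equation}\label{eq:errors}
[Y_+]_m=O\big(|\mu^*/\mu|^me^{-4\pi y_0m}\big),\qquad [Y_0]_m=O\big(|\mu^*/\kappa|^m\big).
\end{equation}
For fixed non-real $E$, both terms in \eqref{eq:errors} decay exponentially. For the first this holds because $|\mu^*/\mu|=1$ at $E_0$ and $D$ is small. For the second it holds by Lemma~\ref{lem:mu}$(3)$.

If $F$ is holomorphic on a strip, then $[F]_m$ does not depend on the line used to compute it. So \eqref{eq:Bpm} gives
\begin{align*}
k_+[X_+]_m+k_+^{-1}[Y_+]_m&=[X_0]_m+[Y_0]_m,\\
k[X_-]_m+k^{-1}[Y_-]_m&=r[X_0]_m+r^{-1}[Y_0]_m .
\end{align*}
Eliminate $[X_0]_m$ and use \eqref{eq:mainterms} and \eqref{eq:errors}. The result is
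\[
[X_-]_m+k^{-2}v(E,m\alpha)=\frac{rk_+}{k}(\mu\mu^*)^mw(E,m\alpha)+O(e^{-\delta m}),
\]
where $\delta>0$ and the implied constant depend on $E$. Taking the determinant with $w(E,m\alpha)$ removes the first term on the right. We obtain
\begin{equation}\label{eq:hm}
h_m(E):=-\frac{\det\big([X_-]_m,\,w(E,m\alpha)\big)}{\det\big(v(E,m\alpha),\,w(E,m\alpha)\big)}=k^{-2}+O(e^{-\delta m}).
\end{equation}

The definition of $h_m$ involves only the lines $y=\pm y_0$. Hence $h_m$ is holomorphic on all of $D$, and $|h_m|\le C^m$ there. By \eqref{eq:hm}, Lemma~\ref{lem:hartogs} applies to the differences of consecutive terms of this sequence. So $h_m$ converges uniformly near $E_0$. Its limit $\chi$ is holomorphic and equals $k^{-2}$ at the non-real points.

\smallskip
\emph{Step 4. Continuation to $\T$.} The function
\[
\tilde B=X_-+\chi Y_-=\sum_{m\in\Z}\beta_m(E)\zeta^m
\]
is holomorphic for $E$ near $E_0$ and $y$ near $-y_0$. The part of the series with $m\ge0$ converges for all $y>-y_0$, and $\|\beta_{-m}\|\le Ce^{2\pi y_0m}$ for $m>0$.

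For non-real $E$ we have $\tilde B=k^{-1}B_-$, which is holomorphic up to a line with $y>0$. So $\beta_{-m}(E)$ decays exponentially for each non-real $E$. By Lemma~\ref{lem:hartogs}, the decay is uniform near $E_0$. Hence $\tilde B$ extends holomorphically to a neighborhood of $\{E_0\}\times\T$.

By analytic continuation, $\tilde B$ intertwines $A$ with $A'$, and $\det\tilde B=\chi(E)$. Since $\tilde B(E_0,\cdot)\not\equiv0$, Lemma~\ref{lem:irred} gives $\chi(E_0)\ne0$. Thus $B=\chi^{-1/2}\tilde B$ is the required conjugacy.

\smallskip
\emph{Step 5. Uniqueness.} A conjugacy carries frames to frames. So \eqref{eq:twist} implies \eqref{eq:defg} up to a power of $q$, and $g$ is unique modulo $\Z+\alpha\Z$.

Let $B_1,B_2$ be two conjugacies with the same $g$. The eigenvalues of $B_1^{-1}B_2$ do not depend on $z$. If $c$ is one of them at $E=E_j$, then Lemma~\ref{lem:irred} applies to $X=B_1^{-1}B_2-cI$. So $B_2=\pm B_1$ at $E_j$ for all large $j$, and hence identically.
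\end{proof}

\section{Isospectral Deformations via a Riemann--Hilbert Problem}\label{sec.4}

We now construct operators with prescribed $g$ and $f$. This section makes no assumption on the acceleration.

By a \emph{standard neighborhood} $V$ of $\Sigma$ we mean a finite union of open ellipses with disjoint closures, each symmetric about $\R$ and meeting $\Sigma$. Such neighborhoods can be chosen arbitrarily small. We write $\Gamma$ for the positively oriented boundary of $V$. The exterior of $V$, which includes $\infty$, is connected.

\begin{prop}\label{prop:dressing}
Let $J\in\cJ$ and $f,g\in\cO(\Sigma)$. Assume that for all non-real $E$ near $\Sigma$ and all $t\in[0,1]$, the cocycle $A(E,\cdot)$ is uniformly hyperbolic on the line $y=t\im g(E)$. Then the following statements hold.

$(1)$ There exist $J'\in\cJ$ isospectral with $J$ and a real holomorphic $\SL(2,\C)$-valued function $B$ near $\Sigma\times\T$ which obey \eqref{eq:twist}.

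$(2)$ If $g=0$, there is also a real conjugacy $C$ from $A$ to $A'$ which is holomorphic for $E\notin\Sigma$, including $E=\infty$. It is diagonal and positive at $E=\infty$, and $C=BM(e^{f/2})$ near $\Sigma$.
\end{prop}

\begin{proof}
Fix a small standard neighborhood $V$, and put $A_t(E,z)=A(E,z+tg(E))$. For non-real $E$ near $\overline V$, and for all $E$ near $\Gamma$, the cocycle $A$ is uniformly hyperbolic on the strip between $y=0$ and $y=\im g(E)$. By Lemmas~\ref{lem:frame} and~\ref{lem:outside}, we have $d=0$ there, and the exponent equals $L(E)$.

\smallskip
\emph{Step 1. The gluing map.} Cover $\Gamma$ by small discs $D_i$ carrying frames $P_i$ on these strips. By Lemma~\ref{lem:frame}, on overlaps
\[
(\partial_zP_j)P_j^{-1}-(\partial_zP_i)P_i^{-1}=2\pi i\,n_{ij}(\Pi^u-\Pi^s),\qquad n_{ij}\in\Z .
\]
The additive Cousin problem is solvable on every planar open set. So there are holomorphic functions $h_i(E)$ on $D_i$ such that
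\[
\Xi=(\partial_zP_i)P_i^{-1}+h_i\,(\Pi^u-\Pi^s)
\]
does not depend on $i$. The function $\Xi$ is traceless and obeys
\[
\partial_zA(z)=\Xi(z+\alpha)A(z)-A(z)\Xi(z).
\]
Replacing it by $(\Xi+\Xi^*)/2$, we may assume that it is real.

Let $\Psi(z_1,z_0)$ be the propagator of the equation $\partial_z\Psi=\Xi\Psi$ along the segment from $z_0$ to $z_1$. The last identity gives $A(z_1)\Psi(z_1,z_0)=\Psi(z_1+\alpha,z_0+\alpha)A(z_0)$. Therefore
\[
G_t(E,\theta)=M\big(e^{-tf(E)/2}\big)\,\Psi\big(\theta,\theta+tg(E)\big)
\]
is a real conjugacy from $A_t$ to $A$. It is holomorphic near $\Gamma\times\T$ and continuous in $t$, and $G_0=I$.

We seek $\Phi_{\rm in}(E,\theta)$, holomorphic in $V$, and $\Phi_{\rm out}(E,\theta)$, holomorphic in the exterior, such that
\begin{equation}\label{eq:RH}
\Phi_{\rm in}=\Phi_{\rm out}G_t\ \text{ on }\Gamma,\qquad \Phi_{\rm out}(\infty,\theta)=I .
\end{equation}

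\smallskip
\emph{Step 2. Solvability.} Fix $t\in[0,1]$ and $\theta\in\T$. The function $G_t$ defines a bundle with trivial determinant on the $E$-sphere. Its sections are the pairs $(v_{\rm in},v_{\rm out})$ with $v_{\rm out}=G_tv_{\rm in}$ on $\Gamma$. By the Birkhoff--Grothendieck theorem, \eqref{eq:RH} is uniquely solvable unless there is a non-zero section with $v_{\rm out}(\infty)=0$. Suppose there is one. Since $G_t$ is real, we may take it real.

For $v=(v_1,v_2)\in\C^2$, set $Q(E,z;v)=\det(\Pi^uv,\Pi^sv)$. The expression of the Green function through the two decaying solutions gives, for real $x$,
\begin{equation}\label{eq:green}
Q(E,x;v)=\xi^T(J_x-E)^{-1}\xi+v_1v_2,\qquad \xi=a(x-\alpha)v_1\delta_{-1}-v_2\delta_0 .
\end{equation}
The function $Q_0(E)=Q(E,\theta;v_{\rm out}(E))$ is holomorphic in the exterior. By Lemma~\ref{lem:outside}, it is $O(E^{-2})$ at infinity. Since $G_t$ has determinant one and preserves the splittings,
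\[
Q_0(E)=Q\big(E,\theta+tg(E);v_{\rm in}(E)\big),\qquad E\in\Gamma .
\]

Let $p$ be a real polynomial which is non-negative on $\Sigma$, and let $\varphi$ be a non-negative trigonometric polynomial. Shifting the contour in $x$, we get
\begin{align*}
&-\frac1{2\pi i}\oint_\Gamma\int_\T p(E)\,\varphi(x)\,Q\big(E,x+tg(E);v_{\rm in}(E)\big)\,dx\,dE\\
&\qquad=-\frac1{2\pi i}\int_\T\oint_\Gamma p(E)\,\varphi\big(x-tg(E)\big)\,Q\big(E,x;v_{\rm in}(E)\big)\,dE\,dx\\
&\qquad=\int_\T\int_\Sigma p(E)\,\varphi\big(x-tg(E)\big)\,\xi(E,x)^T\,d\rho_x(E)\,\xi(E,x)\,dx\ \ge\ 0 .
\end{align*}
Here $\rho_x$ is the $2\times2$ spectral measure of $J_x$ for the vectors $\delta_{-1},\delta_0$. The second equality follows from \eqref{eq:green} and the spectral theorem. The inequality holds because $g$ and $\xi$ are real on $\Sigma$.

Let $\varphi$ run through the Fej\'er kernels centered at $\theta$. It follows that
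\[
\Lambda(p):=-\frac1{2\pi i}\oint_\Gamma p\,Q_0\,dE\ge0\quad\text{whenever }p\ge0\text{ on }\Sigma .
\]
But $\Lambda(1)=0$, because $Q_0=O(E^{-2})$. Applying the inequality to $\max_\Sigma|p|\pm p$, we see that $\Lambda$ vanishes on all polynomials. Hence $Q_0\equiv0$.

So one of $\Pi^uv_{\rm out}$, $\Pi^sv_{\rm out}$ vanishes identically. Assume that it is the first; otherwise use backward iterates below. Then $v_{\rm in}(E)$ lies in the stable direction of $A_t(E,\cdot)$ at $\theta$ for $E\in\Gamma$. By analytic continuation, the same holds for all non-real $E\in V$. Note that $v_{\rm in}$ does not vanish identically on any component of $V$. The subharmonic functions
\[
n^{-1}\log\big\|A_t^{(n)}(E,\theta)\,v_{\rm in}(E)\big\|
\]
thus converge to $-L(E)$ almost everywhere in $V$. They are dominated by the integrable function $\mathrm{const}+\big|\log\|v_{\rm in}\|\big|$. Hence $\Delta L\le0$ in $V$ in the sense of distributions. This contradicts \eqref{eq:thouless}.

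So \eqref{eq:RH} has a unique solution for all $t$ and $\theta$. It has determinant one by Liouville's theorem, and it is real by uniqueness. Unique solvability is equivalent to the invertibility of the associated singular integral operator on $\Gamma$; see \cite{CG}. Therefore the solution is continuous in $t$ and holomorphic in $\theta$ near $\T$.

\smallskip
\emph{Step 3. The new Jacobi matrix.} The two functions
\[
\Phi_{\rm in}(E,\theta+\alpha)A_t(E,\theta)\Phi_{\rm in}(E,\theta)^{-1},\qquad
\Phi_{\rm out}(E,\theta+\alpha)A(E,\theta)\Phi_{\rm out}(E,\theta)^{-1}
\]
agree on $\Gamma$. They define an entire function of $E$ with determinant one, which is $E\diag(1/a,0)+O(1)$ at infinity. It must have the form
\[
\begin{bmatrix}(E-b')/a&-\sigma\\ 1/\sigma&0\end{bmatrix},
\]
with real-analytic functions $b'$ and $\sigma\ne0$ of $\theta$. At $t=0$ we have $\sigma=1/a$, so $\sigma>0$ for all $t$.

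Take $t=1$, and put $c=(a\sigma)^{-1/2}$. Conjugation by $\diag(c,c^{-1})$ brings the matrix to the form \eqref{eq:transfer}, with coefficients $b'$ and $a'(\theta)=a(\theta)c(\theta)/c(\theta+\alpha)$. This defines $J'\in\cJ$. Set
\[
B=\diag(c,c^{-1})\,\Phi_{\rm in},\qquad C=\diag(c,c^{-1})\,\Phi_{\rm out}.
\]
Then $B$ obeys \eqref{eq:twist}, and $C$ conjugates $A$ to $A'$ in the exterior. So $L'=L$ in the exterior. Both functions are harmonic off $\R$ and subharmonic on $\C$, hence they agree everywhere.

If $g=0$, then \eqref{eq:RH} reads $C=BM(e^{f/2})$ on $\Gamma$. This formula continues $C$ to $V\setminus\Sigma$.
\end{proof}

\section{Triangular Intertwining Operators -- Proof of Theorem~A}\label{sec.5}

Let $J,J'\in\cJ$ be isospectral, and let $B$ be a conjugacy from $A$ to $A'$ which is holomorphic near $\Sigma\times\T$. By a \emph{completion} of $B$ we mean a pair $(C,\eta)$ with the following properties:
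\begin{itemize}
\item $C$ is a conjugacy from $A$ to $A'$, holomorphic for $E\notin\Sigma$, including $E=\infty$;
\item $\eta$ is a non-vanishing holomorphic germ along $\Sigma$, and $C=BM(\eta)$ near $\Sigma$.
\end{itemize}
Proposition~\ref{prop:dressing}$(2)$ produces a completion with $\eta=e^{f/2}$. Note that for $n\in\Z$, the function $(A')^{(n)}B$ is a conjugacy from $A$ to the transfer matrix of $S^nJ'$.

\begin{lemma}\label{lem:degree}
There is exactly one $n\in\Z$ for which $(A')^{(n)}B$ has a completion. The completion is unique up to the change $(C,\eta)\mapsto(CM(\lambda),\lambda\eta)$ with a constant $\lambda\ne0$.
\end{lemma}

\begin{proof}
Cover the sphere by a neighborhood of $\Sigma$, on which we put $C_0=B$, and by discs disjoint from $\Sigma$, exactly one of which contains $\infty$. On these discs, Lemma~\ref{lem:outside} provides holomorphic conjugacies $C_i$. By \eqref{eq:allconj}, $C_i=C_jM(\eta_{ij})$ on overlaps.

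The functions $\eta_{ij}$ are the transition functions of a line bundle on the sphere. Completions correspond to its non-vanishing holomorphic sections. So a completion exists exactly when the degree is zero, and it is then unique up to a constant.

When $B$ is replaced by $A'B$, we may replace each $C_i$ by $A'C_i$, except on the disc around $\infty$. There the holomorphic conjugacy is $A'C_iM(E)$, again by Lemma~\ref{lem:outside}. So each shift changes the degree by one, always in the same direction.
\end{proof}

By Lemma~\ref{lem:outside}, any completion obeys $C(\infty,\theta)=\diag(c(\theta),c(\theta)^{-1})$. The leading order of the conjugacy equation at infinity gives
\begin{equation}\label{eq:c}
c(\theta+\alpha)/c(\theta)=a(\theta)/a'(\theta).
\end{equation}
So $c/|c|$ is constant on $\T$, and we can normalize the completion by $c>0$.

\begin{prop}\label{prop:QR}
Let $(C,\eta)$ be a completion of $B$ with $C$ real and $c>0$. Then $\eta^2=e^f$ with $f\in\cO(\Sigma)$, the family $T_fJ$ is defined, and $J'=T_fJ$.
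\end{prop}

\begin{proof}
Fix $\theta$, suppress it from the notation, and put $c_n=c(\theta+n\alpha)$. For $E\notin\Sigma$, let $s$ and $u$ be solutions for $J$ at energy $E$ which decay at $+\infty$ and $-\infty$, respectively. Let $W=a_n(s_{n+1}u_n-s_nu_{n+1})$ be their Wronskian. Then $(J-E)^{-1}(m,n)=s_mu_n/W$ for $m\ge n$.

The conjugacy $C$ maps $s,u$ to solutions $s',u'$ for $J'$. Set
\[
K(m,n)=\frac{s'_mu_n}{W},\qquad \tilde K(m,n)=\frac{u'_ms_n}{W}.
\]
These kernels do not depend on the normalization of $s,u$, and they are holomorphic in $E\in\C\setminus\Sigma$. With $\Gamma$ the boundary of a small standard neighborhood $V$, define the real matrices
\[
R=-\frac1{2\pi i}\oint_\Gamma K\,dE,\qquad \tilde R=-\frac1{2\pi i}\oint_\Gamma\tilde K\,dE .
\]
Both kernels solve the equation for $J'$ in $m$ and the equation for $J$ in $n$. Hence
\begin{equation}\label{eq:intertwine}
J'R=RJ,\qquad J'\tilde R=\tilde RJ .
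\end{equation}

As $E\to\infty$, we have $u'_m/u_m\to c_m$ and, by \eqref{eq:c}, $s'_m/s_m\to c_m^{-1}$. The Green function is $-E^{-1}\delta_{mn}+O(E^{-2})$. Expanding the contour, we find that $R$ is upper triangular with diagonal $c_n^{-1}$, and that $\tilde R$ is lower triangular with diagonal $c_n$.

For fixed $n$, the solution $m\mapsto(s_mu_n-u_ms_n)/W$ is polynomial in $E$. Its image under $B=CM(\eta^{-1})$ is $\eta^{-1}K-\eta\tilde K$, which is therefore holomorphic in $V$. It follows that
\begin{equation}\label{eq:otherside}
R=-\frac1{2\pi i}\oint_\Gamma\eta^2\tilde K\,dE,\qquad \tilde R=-\frac1{2\pi i}\oint_\Gamma\eta^{-2}K\,dE .
\end{equation}
By uniform hyperbolicity on $\Gamma$, the kernel $\tilde K(m,n)$ decays exponentially in $n-m\ge0$, and $K(m,n)$ decays exponentially in $m-n\ge0$, with uniform constants. Together with triangularity, \eqref{eq:otherside} shows that $R$ and $\tilde R$ are bounded.

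For a polynomial $h$, the equation in $n$ gives $-\frac1{2\pi i}\oint h\tilde K\,dE=\tilde R\,h(J)$. By Runge's theorem this extends to $h=\eta^2$. So
\[
R=\tilde R\,\eta^2(J).
\]
By \eqref{eq:intertwine}, $\tilde R^T\tilde R$ commutes with $J$. Hence $\tilde R^TR=\tilde R^T\tilde R\,\eta^2(J)$ is a symmetric matrix. It is also upper triangular with unit diagonal, so $\tilde R^TR=I$. Then $I-R\tilde R^T$ is idempotent and strictly upper triangular, hence zero.

Thus $R^{-1}=\tilde R^T$ is bounded and upper triangular, and
\[
R^TR=\eta^2(J)\,\tilde R^TR=\eta^2(J).
\]
In particular $\eta^2>0$ on $\Sigma$, so $\eta^2=e^f$ with $f\in\cO(\Sigma)$. By \eqref{eq:intertwine}, $J'=RJR^{-1}=T_fJ$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
We start with an observation. Let $J'\in\cJ$ be isospectral with $J$, and assume that \eqref{eq:twist} holds near $\Sigma\times\T$ with $g\in\cO(\Sigma)$. Since $g$ is real on $\Sigma$, the accelerations agree there. Since conjugacies carry frames to frames, we conclude that
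\begin{equation}\label{eq:obs}
J'\in\Iso(J),\qquad \mu_{J'}=\mu_Je^{-2\pi ig}.
\end{equation}

$(1)$ By Remark~\ref{rem:patch}, $\mu_{J'}\in\cM(J)$ for every $J'\in\Iso(J)$. Conversely, let $\mu=\mu_Je^{-2\pi ig}\in\cM(J)$. For non-real $E$ near $\Sigma$, the inequality
\[
\log|\mu_J(E)|+2\pi t\im g(E)<L(E)
\]
holds for $t=0$ and $t=1$, hence for all $t\in[0,1]$. Use it at $E$ and at $\bar E$. By \eqref{eq:max}, $L(E,\cdot)$ is constant and positive near $y=t\im g(E)$. By (F1), Proposition~\ref{prop:dressing} applies, say with $f=0$. By \eqref{eq:obs}, it yields an element $J^g\in\Iso(J)$ with multiplier $\mu$.

$(2)$ Apply Proposition~\ref{prop:dressing} with $g=0$ and then Proposition~\ref{prop:QR}. We find that $T_fJ$ is defined. By \eqref{eq:obs}, it lies in $\Iso(J)$ and has multiplier $\mu_J$. The same argument applies to every element of $\Iso(J)$. The shift also preserves $\Iso(J)$ and the multiplier, as one sees by taking $B=A$ and $g=0$ in \eqref{eq:twist}.

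Let $R_1$ be the factor which defines $T_{f_1}J$, and let $R_2$ be the factor which defines $T_{f_2}(T_{f_1}J)$. Then
\[
(R_2R_1)^TR_2R_1=R_1^Te^{f_2(R_1JR_1^{-1})}R_1=R_1^TR_1e^{f_2(J)}=e^{(f_1+f_2)(J)} .
\]
So $T_{f_2}T_{f_1}=T_{f_1+f_2}$. Constants act trivially, and $T_f$ commutes with $S$. Thus we have a group action.

Suppose that $T_fJ=S^nJ$. Proposition~\ref{prop:dressing} gives a conjugacy $B$ from $J$ to $S^nJ$ with a completion $(C,e^{f/2})$. The hypotheses of Theorem~B hold at each point of $\Sigma$ for any two elements of $\Iso(J)$. Indeed, (i) is Lemma~\ref{lem:outside}, (ii) follows from (F3), and \eqref{eq:transfer} is homotopic to a constant.

By the uniqueness in Theorem~B, $B=\pm A^{(n)}$ with a locally constant sign. So $A^{(n)}$ has a completion $(C,\pm e^{f/2})$. But the identity has the completion $(I,1)$. Lemma~\ref{lem:degree} gives $n=0$, and then it shows that $e^f$ is constant. Hence the action is free.

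$(3)$ We have seen that each orbit lies in a fiber. Since every element of $\Iso(J)$ can play the role of $J$, it remains to consider $J'\in\Iso(J)$ with $\mu_{J'}=\mu_J$.

By \eqref{eq:defg}, Theorem~B holds with $g=0$ at each point of $\Sigma$. The local conjugacies are unique up to sign. By Remark~\ref{rem:patch}, they patch to a conjugacy $B$ near $\Sigma\times\T$. After replacing $J'$ by a shift, Lemma~\ref{lem:degree} gives a completion $(C,\eta)$, which we normalize by $c>0$.

By uniqueness, $B^*=\pm B$ with a locally constant sign. So $(C^*,\pm\eta^*)$ is a completion of $B$ as well, and $C^*=CM(\lambda)$ with a constant $\lambda$. Evaluation at $E=\infty$ gives $\lambda=1$. Thus $C$ is real, and Proposition~\ref{prop:QR} shows that $J'=T_fJ$.

$(4)$ Write $\mu_{J'}=\mu_Je^{-2\pi ig}$. By the proof of $(1)$ and by $(3)$, $J'=S^nT_fJ^g$ for some $n$ and $f$. Each of these three operations is implemented by a real conjugacy near $\Sigma\times\T$, and their product obeys \eqref{eq:twist}. Since $B$ and $B^{-1}$ are bounded, $B$ identifies the $\ell^2$ solutions of the two equations.
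\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:even}]
Let $(Fu)_n=u_{-n}$, and define $(\iota J)_\theta=FJ_{-\theta}F$. A family is symmetric exactly when it is fixed by $\iota$. Clearly $\iota S=S^{-1}\iota$. If $R$ is the factor which defines $T_fJ$, then by transposition $T_fJ=(R^T)^{-1}JR^T$. The matrix $R_1=F(R^T)^{-1}F$ is upper triangular together with its inverse, and $R_1^TR_1=Fe^{-f(J)}F$. Hence $\iota T_f=T_{-f}\iota$.

$(1)$ Let $J_1$ and $J_2=S^nT_fJ_1$ be symmetric elements of $\Iso(J)$. Applying $\iota$ gives $J_2=S^{-n}T_{-f}J_1$. By freeness, $n=0$ and $f$ is constant. So each fiber contains at most one symmetric element.

Now let $J'\in\Iso(J)$ be symmetric, and let $g$ be as in Theorem~A$(4)$. The conjugacy \eqref{eq:twist} identifies the solutions for $J_{\theta+g(E)}$ with those for $J'_\theta$. This identification is analytic, preserves Wronskians, and commutes with the shift. Reflecting the solutions by $F$, we obtain \eqref{eq:twist} with $-g$ in place of $g$. By the uniqueness in Theorem~B, $2g$ takes values in $\Z+\alpha\Z$, so it is locally constant. There are only countably many such germs along $\Sigma$. Hence only countably many fibers contain a symmetric element.

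$(2)$ We claim that $\cJ_1$ contains a neighborhood of $J$. The spectrum depends continuously on $J$. The Lyapunov exponent is continuous \cite{BJ,JKS}, and the acceleration is upper semicontinuous \cite{A}. So on the spectrum of any nearby family we have $L>0$ and $\omega\le1$. By (F1) and (F3), $\omega\neq0$ there, which proves the claim.

Suppose $J^{(t_0)}=J$. For $t$ near $t_0$, the path lies in the countable set from $(1)$, so it is constant there. The set $\{t:J^{(t)}=J\}$ is therefore open and closed, and the path is constant.
\end{proof}

\end{document}
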